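\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{microtype}
\usepackage{mathrsfs}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
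\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Om}{\widetilde{\Omega}_\kappa}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Stratified braid groups: injectivity and higher homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Prescribing the multiplicities of the critical points of a monic squarefree complex polynomial defines an equicritical stratum. We determine the fundamental group of every stratum with $p \ge 3$ distinct critical points, by proving Salter's conjecture that the monodromy in the braid group of the roots and critical points is injective. We also show that the universal cover of such a stratum is homotopy equivalent to an infinite wedge of $(p-1)$-spheres, so that an equicritical stratum is aspherical exactly when $p \le 2$. Both results come from a connectivity theorem for systems of arcs of winding number zero on a punctured sphere.
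\end{abstract}

\maketitle

\section{Introduction}

Let $n \ge 2$, and let $\kappa = \{k_1, \dots, k_p\}$ be a partition of $n-1$. Write $\Conf_n(\C)[\kappa]$ for the space of monic squarefree polynomials of degree $n$ having $p$ distinct critical points, of multiplicities $k_1, \dots, k_p$. Salter began the topological study of these \emph{equicritical strata} in \cite{Sal23}, with the following problem.

\para{Question (Salter)} Identify the \emph{stratified braid group} $\B_n[\kappa] := \pi_1(\Conf_n(\C)[\kappa])$, and decide whether the stratum is aspherical.

\medskip

Along a loop in the stratum, the roots and the critical points move without colliding. This gives monodromy homomorphisms
\[
\rho: \B_n[\kappa] \to B_{n+p} \qquad \text{and} \qquad \bar\rho: \B_n[\kappa] \to B_n,
\]
the second of which remembers only the roots. The main theorem of \cite{Sal23} computes the image of $\bar\rho$ when $n$ is large compared to $\gcd(\kappa)$. The sequel \cite{Sal24} extends this to all $\kappa$ with $p \ge 2$, and shows that the image of $\rho$ is then the \emph{framed braid group} $B_\kappa[\psi]$, consisting of the braids that preserve the winding numbers of arcs measured against $df/f$ (see Section \ref{section:framed}).

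This leaves the kernel. Huxford--Salter \cite{HS24} showed that it is nontrivial when $p = 2$, and Salter conjectured that it is trivial when $p \ge 3$ \cite[Conjecture 1.2]{Sal24}. To our knowledge, neither this conjecture nor the question of asphericity has been settled for any stratum with $p \ge 3$; see \cite[Section 1.6.5]{CMST26} for a recent account of the former. We settle both for all strata.

\begin{maintheorem}\label{mainthm:pi1}
Let $\kappa$ be a partition of $n-1$ with $p \ge 3$ parts. Then $\rho$ is an isomorphism
\[
\B_n[\kappa] \cong B_\kappa[\psi],
\]
and the universal cover of $\Conf_n(\C)[\kappa]$ is homotopy equivalent to a wedge of countably infinitely many spheres of dimension $p-1$. In particular, an equicritical stratum is a $K(\pi,1)$ space if and only if $p \le 2$.
\end{maintheorem}

\begin{remark}
For $p \ge 3$, it follows that $\pi_i(\Conf_n(\C)[\kappa])$ vanishes for $2 \le i \le p-2$ and is free abelian of infinite rank for $i = p-1$. The group $\B_n[\kappa]$ inherits from $B_{n+p}$ the properties of being torsion-free, residually finite, and having solvable word problem. In the other direction, $B_\kappa[\psi]$ is finitely presented, and indeed of type $F_{p-1}$, since it acts freely on a $(p-2)$-connected space with a quotient of finite homotopy type.
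\end{remark}

Theorem \ref{mainthm:pi1} completes the main theorem of \cite{Sal23} to a short exact sequence. Let $Z$ be the set of roots of the base polynomial, and let $B_\kappa(\C \setminus Z)$ be the group of braids on $p$ strands in $\C \setminus Z$ that preserve the weights $k_1, \dots, k_p$. If such a braid has strands $\gamma_1, \dots, \gamma_p$, then $\sum k_j \gamma_j$ is a cycle, and we obtain a homomorphism $\AJ_\kappa: B_\kappa(\C \setminus Z) \to H_1(\C \setminus Z;\Z)$. Let $\phi_\kappa$ be the crossed homomorphism of \cite{Sal23}, whose kernel is the group of braids of the roots that preserve winding numbers mod $\gcd(\kappa)$.

\begin{corollary}\label{corollary:roots}
For $p \ge 3$, there is an exact sequence
\[
1 \to \ker(\AJ_\kappa) \to \B_n[\kappa] \xrightarrow{\ \bar\rho\ } \ker(\phi_\kappa) \to 1.
\]
\end{corollary}

Chen--Mullane--Salter--Tahar \cite[Section 1.6.5]{CMST26} ask more generally when a fiber of the residue map on a stratum of meromorphic differentials is $\pi_1$-injective. Combined with their fibration theorem, our result answers this for generic fibers in genus zero when all poles are simple. Let $\cH = \cH(k_1, \dots, k_p, -1^{n+1})$ be the stratum of differentials on $\CP^1$ with labeled zeroes and poles of these orders. A vector $\lambda$ of residues is \emph{nonresonant} if no nonempty proper subset of its entries sums to zero.

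\begin{corollary}\label{corollary:isores}
Let $p \ge 2$, let $\lambda$ be nonresonant, and let $\cF$ be a component of the locus in $\cH$ with residues $\lambda$. Then $\pi_1(\cF) \to \pi_1(\cH)$ is injective if and only if $p \ge 3$. In that case the universal cover of $\cF$ is homotopy equivalent to an infinite wedge of $(p-1)$-spheres.
\end{corollary}

\para{The framed cover} The homomorphism $\rho$ defines a regular covering $\T_\kappa \to \Conf_n(\C)[\kappa]$, possibly disconnected, with deck group $B_\kappa[\psi]$. It is connected exactly when $\rho$ maps onto $B_\kappa[\psi]$, and its fundamental group is $\ker(\rho)$. Everything above follows from one statement, valid for all $p$.

\begin{maintheorem}\label{mainthm:wedge}
For every partition $\kappa$ of $n-1$ with $p \ge 1$ parts, $\T_\kappa$ is homotopy equivalent to a wedge of countably infinitely many spheres of dimension $p-1$.
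\end{maintheorem}

Thus the known exceptions are the first two cases of a general pattern. For $p = 1$, the theorem says that $\rho$ is not surjective. For $p = 2$, it says that $\rho$ is surjective with kernel free of infinite rank, in agreement with \cite{Sal24, HS24}. The proof does not use the main results of those papers.

\para{Merging a root with critical points} We replace $\T_\kappa$ by a $(p-1)$-dimensional complex built from systems of arcs of winding number zero, and show that it is $(p-2)$-connected by induction on the number of roots. Fix a root $z$, and join it to $t$ of the critical points by disjoint arcs, called \emph{tethers}. Collapsing the tethers merges these points into one critical point, so we reach a problem with one fewer root and $p-t+1$ critical points. The resulting loss of connectivity is exactly what a nerve argument over the complex of tethers can afford. The one exception occurs when $z$ is tethered to a single critical point of multiplicity one, for then the two cancel. We handle this by moving the cancelled pair out to infinity, where a second use of the inductive hypothesis applies.

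\para{Related work} Arcs of winding number zero were introduced into this problem in \cite{Sal24}, which proves that a graph formed from them is connected and proposes them as a route to injectivity. Our model for $\T_\kappa$ is a coarse form of the strip decomposition of \cite{Sal23}; related decompositions appear in \cite{DM22, CMST26}. The surgery and link arguments of Section \ref{section:tethers} are those of Hatcher \cite{Hat91}, Hatcher--Wahl \cite{HW10} and Hatcher--Vogtmann \cite{HV17}, and Lemma \ref{lemma:nerve} is a variant of Bj\"orner's nerve theorem \cite{Bjo03}. The new ingredient is the induction of Section \ref{section:connectivity}.

The question above is modeled on a conjecture of Kontsevich--Zorich for strata of holomorphic differentials. By different methods, Chen--Huang--Qiu--Yu have recently found non-aspherical strata of differentials in genus one \cite{CHQY26a} and in higher genus \cite{CHQY26b}. The latter paper also discusses Salter's identification of the fundamental groups of strata with many simple zeroes, which is a higher-genus counterpart of the first part of Theorem \ref{mainthm:pi1}.

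\para{Outline} Section \ref{section:framed} sets up winding numbers and constructs $\T_\kappa$. In Section \ref{section:model}, we show that $\T_\kappa$ is homotopy equivalent to a poset $\cP$ of arc systems. Section \ref{section:tethers} collects what we need about tethers, and Section \ref{section:connectivity} proves that $\cP$ is $(p-2)$-connected. The results stated above are deduced in Section \ref{section:proofs}.

\section{Winding numbers and the framed cover}\label{section:framed}

The material here is drawn from \cite[Section 4]{Sal23} and \cite[Section 2]{Sal24}. We define winding numbers homologically, since in this form they visibly survive the collapsing operations of Section \ref{section:connectivity}.

\subsection{Weighted spheres}

\begin{definition}[Weighted sphere]
A \emph{weighted sphere} is an oriented $2$-sphere $S$ with the following distinct marked points: a set $Z$ of $n \ge 2$ \emph{roots}, a set of $p \ge 1$ \emph{critical points}, and a point $\infty$. Each root has weight $-1$. The critical points have positive integer weights summing to $n-1$, and those of weight $1$ are called \emph{simple}. For $X \subset S$, we write $\wt(X)$ for the total weight of the roots and critical points in $X$. Thus $\wt(S) = -1$.
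\end{definition}

An \emph{arc} is an embedded path that joins two distinct marked points and meets no others, taken up to isotopy through such paths. A \emph{root arc at $z$} is an arc from the root $z$ to $\infty$. Two arcs are \emph{disjoint} if they have representatives with disjoint interiors, and a \emph{system} is a set of distinct, pairwise disjoint arcs.

We use two standard facts freely (see \cite[Sections 1.2.7 and 2.3]{FM12}). Any finite set of arcs can be realized with every pair in minimal position, and the disjoint realization of a system is unique up to ambient isotopy. We may therefore cut along a system, and identify the other arcs disjoint from it with arcs on the pieces. Likewise, if a system forms a tree, we may collapse the tree to a marked point, and identify the arcs missing the tree with the arcs missing that point.

Let $\alpha, \beta$ be root arcs at $z$. The cycle $\alpha - \beta$ bounds a $2$-chain $D$ in $S$, which has a multiplicity at each marked point other than $z$ and $\infty$. Set
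\[
\lk(\alpha, \beta) = \sum_{x \ne z, \infty} \wt(x) \mult_x(D).
\]
The weights in this sum add up to zero, so the result is independent of $D$. It is invariant under isotopy, and $\lk(\alpha,\gamma) = \lk(\alpha,\beta) + \lk(\beta,\gamma)$.

\begin{definition}[Winding number function, admissible]
A \emph{winding number function} on $S$ is an integer-valued function $\psi$ on the set of root arcs such that $\psi(\beta) - \psi(\alpha) = \lk(\alpha,\beta)$ whenever $\alpha$ and $\beta$ start at the same root. A root arc $\alpha$ is \emph{admissible} if $\psi(\alpha) = 0$. A system is admissible if it consists of admissible root arcs.
\end{definition}

Such a function is determined by its values on one arc at each root, and these values are arbitrary. We record two special cases of the definition. If $\alpha, \beta$ are disjoint root arcs at $z$, and $D$ is the open bigon lying counterclockwise from $\alpha$ to $\beta$ at $z$, then
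\begin{equation}\label{equation:bigon}
\psi(\beta) - \psi(\alpha) = \wt(D).
\end{equation}
If $c$ is a simple closed curve, $D_c$ is the side of $c$ not containing $\infty$, and $\alpha$ is a root arc at $z$, then the Dehn twist $T_c$ satisfies
\begin{equation}\label{equation:twist}
\psi(T_c \alpha) - \psi(\alpha) = \begin{cases} \pm(1 + \wt(D_c)) & z \in D_c\\ 0 & z \notin D_c, \end{cases}
\end{equation}
with a sign that depends only on the convention for twists. This is the twist-linearity axiom of \cite{Sal23, Sal24}. Since the group generated by Dehn twists acts transitively on the root arcs at $z$, our functions agree with the ones used there, up to an overall sign.

Let $A$ be a nonempty admissible system. Its union is connected, so cutting along it divides $S$ into disks, which we call the \emph{polygons} of $A$. The corners of a polygon alternate between \emph{root corners} and \emph{$\infty$-corners}. The weight of a polygon, or of part of one, counts only the marked points in its interior.

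\begin{lemma}\label{lemma:polygon}
Let $\Pi$ be a polygon of $A$ with $2m$ sides.
\begin{enumerate}
\item $\wt(\Pi) = m-1$.
\item Let $z$ be a root in the interior of $\Pi$, and let $\alpha, \beta$ be disjoint root arcs at $z$ lying in $\Pi$. If the sector of $\Pi$ running counterclockwise from $\alpha$ to $\beta$ has weight $K$ and contains $a$ root corners, then $\psi(\beta) - \psi(\alpha) = K - a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two sides at a root corner are arcs of $A$ at the same root. If they are distinct arcs, let $E$ be the closed bigon they bound that does not contain $\Pi$; otherwise let $E$ be the arc itself. By \eqref{equation:bigon}, the interior of $E$ has weight zero, so $\wt(E) = -1$. The $m$ sets $E$ meet only at $\infty$, and their union is the complement of the interior of $\Pi$. Hence $-1 = \wt(\Pi) - m$. For (2), the bigon in $S$ from $\alpha$ to $\beta$ consists of the sector together with $a$ of the sets $E$, and we apply \eqref{equation:bigon}.
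\end{proof}

\subsection{The framed braid group}

A polynomial $f \in \Conf_n(\C)[\kappa]$ makes $\CP^1$ into a weighted sphere $S_f$, with each critical point weighted by its multiplicity. A \emph{leaf} of $f$ is a lift under $f$ of a ray from $0$ to $\infty$ that passes through no critical point. Equivalently, it is a nonsingular horizontal trajectory of $df/f$. Each leaf is a root arc, distinct leaves are disjoint, and all but finitely many of the lifted rays at a given root are leaves.

\begin{lemma}
There is a unique winding number function $\psi_f$ on $S_f$ for which every leaf is admissible.
\end{lemma}

\begin{proof}
By \eqref{equation:bigon}, we must show that a bigon $D$ bounded by two leaves at the same root has weight zero. The gradient field of $\log|f|$ is tangent to the sides of $D$, and has index $-\wt(x)$ at each root or critical point $x$. On the double of $D$, the two corners become a source and a sink. The Poincar\'e--Hopf theorem then reads $2 = 2 - 2\wt(D)$.
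\end{proof}

Fix a basepoint $f_0$, and set $S = S_{f_0}$ and $\psi = \psi_{f_0}$. Let $\Conf_\kappa$ be the space of configurations in $\C$ of $n$ roots and $p$ critical points of weights $\kappa$, with points of equal weight unordered. It contains $\Conf_n(\C)[\kappa]$, and the inclusion induces $\rho$. Its fundamental group $B_\kappa \le B_{n+p}$ consists of the braids that preserve weights. The quotient of $B_\kappa$ by the full twist $\Delta^2$ is the group of weight-preserving mapping classes of $S$, so $B_\kappa$ acts on root arcs.

\begin{definition}[Framed braid group]
The \emph{framed braid group} $B_\kappa[\psi]$ is the stabilizer of $\psi$ in $B_\kappa$.
\end{definition}

A pure braid $b$ preserves $\lk$, so $\psi(b\alpha) - \psi(\alpha)$ depends only on the root at which $\alpha$ starts. These differences are the coordinates of a homomorphism
\begin{equation}\label{equation:chi}
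\chi: PB_{n+p} \to \Z^Z, \qquad \text{with} \quad \ker(\chi) = B_\kappa[\psi] \cap PB_{n+p}.
\end{equation}

\subsection{The framed cover}\label{subsection:cover}

Every polynomial in the stratum has the form
\[
f(\zeta) = c + n \int_0^\zeta \prod_j (u - w_j)^{k_j}\, du,
\]
where the $w_j$ are distinct and $f(w_j) \ne 0$. The set of such $(w_1, \dots, w_p, c)$ is a finite cover of the stratum. By translating $\zeta$, we identify it with $\C \times Y_\kappa$, where $Y_\kappa$ is the subset on which $\sum k_j w_j = 0$. Note that $Y_\kappa$ is the complement of a hypersurface in $\C^p$. In particular, the stratum is connected.

A point of the universal cover of $\Conf_\kappa$ lying over $f \in \Conf_n(\C)[\kappa]$ determines a \emph{marking}, that is, an isotopy class of orientation- and weight-preserving homeomorphisms $h: S \to S_f$. A leaf persists, in the same marked isotopy class, under small perturbations of $f$. Hence $h^*\psi_f$ is locally constant.

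\begin{definition}[Framed cover]
The \emph{framed cover} $\T_\kappa$ is the set of points of the universal cover of $\Conf_\kappa$ that lie over $\Conf_n(\C)[\kappa]$ and satisfy $h^*\psi_f = \psi$.
\end{definition}

By construction, $\T_\kappa \to \Conf_n(\C)[\kappa]$ is a principal $B_\kappa[\psi]$-bundle with monodromy $\rho$. Thus there is an exact sequence
\begin{equation}\label{equation:exact}
1 \to \pi_1(\T_\kappa) \to \B_n[\kappa] \xrightarrow{\ \rho\ } B_\kappa[\psi],
\end{equation}
and the last map is onto if and only if $\T_\kappa$ is connected.

The universal cover of $\Conf_\kappa$ is the product of the Teichm\"uller space $\Teich(S)$ with the universal cover of the affine group $\Aff$. The latter factor is contractible, and its action preserves $\T_\kappa$. So $\T_\kappa$ is homotopy equivalent to its image $\Om \subset \Teich(S)$. By partial fractions \cite[Lemma 2.1]{Sal23}, a marked Riemann sphere lies in $\Om$ exactly when it carries a differential with the following properties: there is a zero of order $k_j$ at the $j$th critical point, the only poles are simple poles of residue $1$ at the roots and a simple pole at $\infty$, and the nonsingular horizontal trajectories are admissible for $\psi$.

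\section{A combinatorial model}\label{section:model}

In this section we reduce the study of $\T_\kappa$ to a problem about arcs. Topological statements about a poset always refer to its order complex.

\begin{definition}[Spanning systems]
An admissible system on $S$ is \emph{spanning} if it contains an arc at every root. Let $\cP$ be the set of spanning systems, ordered by inclusion.
\end{definition}

Every polygon of a spanning system $A$ contains a critical point. Otherwise, by Lemma \ref{lemma:polygon}, it would be a bigon with no marked points inside; its sides would be the same arc, and $S$ would have only two marked points. By Euler's formula, $A$ has $|A| - n + 1$ polygons. Therefore
\begin{equation}\label{equation:dim}
n \le |A| \le n+p-1, \qquad \text{and so} \qquad \dim \cP \le p-1.
\end{equation}

For $T \in \Om$, let $A(T) \in \cP$ be the set of root arcs that the marking carries to leaves. For $A \in \cP$, put
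\[
U_A = \{T \in \Om \mid A \subset A(T)\}.
\]
This set is open, since leaves persist. We will show that it is contractible by describing its points in terms of flat polygons.

\subsection{Flat polygons}

Let $\Pi$ be a polygon of $A$ with $2m$ sides. Say that it contains $q \ge 1$ critical points, with weights $k_1, \dots, k_q$ after relabeling. Then $\sum k_j = m-1$, so $m \ge 2$. Consider the polynomials $g$ with
\[
g'(\zeta) = \prod_{j=1}^q (\zeta - \zeta_j)^{k_j}, \qquad \zeta_1, \dots, \zeta_q \text{ distinct}.
\]
Compactify $\C$ to a disk by adding the circle of directions, and regard it as a $2m$-gon with corners at the directions $e^{\pi i a/m}$. Then $\re g \to +\infty$ at the corners with $a$ even, and $\re g \to -\infty$ at the others. Fix an orientation-preserving identification of $\partial \Pi$ with this circle that takes the $\infty$-corners to the even corners and the root corners to the odd ones. A \emph{marking} of $g$ is an isotopy class of extensions to a homeomorphism of disks carrying the $j$th critical point to $\zeta_j$.

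Let $\cG_\Pi$ be the space of marked polynomials $g$. It is the product of $\C$ (the constant term) with the universal cover of the ordered configuration space $\PConf_q(\C)$, so it is contractible.

Call a side $e$ of $\Pi$ \emph{upper} if $\im g \to +\infty$ in the corresponding sector, and \emph{lower} otherwise. The upper sides are those along which the boundary orientation runs from $\infty$ to a root. Thus each arc of $A$ gives rise to one upper side and one lower side. For $e$ upper and $y \in \R$, let $H_e(y)$ be the component of $g^{-1}(\{\im \ge y\})$ that runs out to infinity through the sector $e$. For $e$ lower, use $\{\im \le y\}$ instead. We say that the height $y$ is \emph{permitted} if $H_e(y)$ contains no critical point. In that case $H_e(y)$ is the image of a branch of $g^{-1}$ on a closed half-plane.

\begin{lemma}\label{lemma:flat}
\leavevmode
\begin{enumerate}
\item For each $g$ and $e$, the permitted heights form a nonempty half-line, and being permitted is an open condition on $(g,y)$.
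\item Choose a permitted height $y_e$ for each side. Then the sets $H_e(y_e)$ are pairwise disjoint. Removing their interiors from $\C$ leaves a $2m$-gon with sides horizontal for $dg$. At the corner between an upper side $e$ and a lower side $e'$, it ends in a half-infinite horizontal strip of width $y_e - y_{e'} > 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any height beyond all the critical values is permitted, and $H_e(y)$ shrinks as $y$ moves outward. This gives the half-line. If $y$ is permitted, then the branch of $g^{-1}$ extends to a slightly larger closed half-plane, as there are only finitely many critical values. For $\tilde g$ near $g$, we have $\deg(\tilde g - g) \le \deg g'$, so $(\tilde g - g)/g'$ is uniformly small on the image of that branch. The branch therefore persists for $\tilde g$, by the implicit function theorem. This proves (1).

If two of the sets $H_e(y_e)$ meet, then the two branches of $g^{-1}$ agree on the overlap of their domains. If the sides are both upper or both lower, one domain contains the other, and so the sides are equal. Otherwise the branches combine to an inverse of $g$ defined on all of $\C$, which is impossible as $m \ge 2$. Finally, for $L$ large, $g^{-1}(\{\re < -L\})$ consists of one univalent sheet at each odd corner. The two neighboring sets $H_e(y_e)$ and $H_{e'}(y_{e'})$ cut from this sheet the disjoint regions $\{\im \ge y_e\}$ and $\{\im \le y_{e'}\}$, which leaves a strip as claimed. The even corners are treated in the same way.
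\end{proof}

\subsection{Cutting and gluing}

\begin{lemma}\label{lemma:contractible}
For every $A \in \cP$, the set $U_A$ is contractible.
\end{lemma}

\begin{proof}
Let $V$ be the space of choices of an element of $\cG_\Pi$ for each polygon $\Pi$ of $A$, together with a permitted height for each side. By Lemma \ref{lemma:flat}, $V$ is an open subset of a trivial vector bundle over $\prod \cG_\Pi$, and meets each fiber in a nonempty convex set. Hence $V$ is contractible. For each root $z$, let $\theta_z: V \to \R_{>0}$ be the sum of the widths of the strips at the corners lying over $z$. Let $V_0 \subset V$ be the subset on which $\theta_z = 2\pi$ for all $z$. We will show that $V_0$ is a retract of $V$, and that $U_A$ is a retract of $V_0$.

\para{Adjusting the widths} A number $t > 0$ acts on $V$ by replacing each $g(\zeta)$, of degree $m$, with $t\, g(t^{-1/m} \zeta)$, and each height $y$ with $ty$. This multiplies every $\theta_z$ by $t$. Apply it with $t = \min(1, 2\pi/\max_z \theta_z)$, so that afterwards $\theta_z \le 2\pi$ for all $z$. For each root $z$, fix an upper side incident to $z$, and raise its height by $2\pi - \theta_z$. The new height is still permitted, and no other root is affected. This is a retraction $V \to V_0$.

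\para{Gluing} A point of $V_0$ determines flat polygons as in Lemma \ref{lemma:flat}. For each arc of $A$, glue the corresponding upper and lower sides by the vertical translation in the coordinates $g$. The forms $dg$ fit together into a holomorphic differential on a Riemann surface, which the markings identify with $S \setminus (Z \cup \{\infty\})$. At each root, the strips close up into a half-infinite cylinder of circumference $2\pi$, so the differential has a simple pole of residue $1$ there. They also close up into a cylinder at $\infty$. The differential is therefore $df/f$ for some $f$ in the stratum, and the arcs of $A$ are leaves of $f$. Since $A$ is admissible and spanning, $h^*\psi_f = \psi$. We obtain a map $\Gamma: V_0 \to U_A$.

\para{Cutting} Let $T \in U_A$ and $\alpha \in A$. The leaves representing $\alpha$ are parametrized by an open interval of angles at its root. Indeed, two such leaves bound a bigon without marked points, and every lifted ray in that bigon is a leaf representing $\alpha$. These angles do not fill the circle, since otherwise the leaves would sweep out the sphere and $n$ would be $1$. Using a partition of unity, we can thus choose a leaf for each $\alpha \in A$, depending continuously on $T \in U_A$.

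Cut along the chosen leaves. Each piece is simply connected and has no root in its interior, so $df/f$ has a primitive $g$ on it. Normalize $g$ so that $\re g = \log|f/f(w)|$, where $w$ is a critical point of $S$ fixed once and for all, and so that $\im g = 0$ on a chosen side of the piece. Each side maps homeomorphically onto a horizontal line. Attach a half-plane along each side, and extend $g$ over it. The result is a Riemann surface homeomorphic to the plane, on which $g$ is a proper holomorphic function. It is therefore a copy of $\C$, and $g$ is a polynomial. There is a unique coordinate $\zeta$ in which $g'$ is monic, $\sum k_j \zeta_j = 0$, and the corners lie in their assigned directions. The marking of $T$ gives a marking of $g$, and the sides lie at permitted heights. We obtain a map $s: U_A \to V_0$ with $\Gamma \circ s = \mathrm{id}$.

Both $\Gamma$ and $s$ are continuous. A small change of the input only displaces the sides and cone points of the flat polygons slightly, and this is a small change in period coordinates on $\Om$ and on $\cG_\Pi$. So $U_A$ is a retract of the contractible space $V$.
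\end{proof}

\begin{proposition}\label{proposition:model}
The framed cover $\T_\kappa$ is homotopy equivalent to $\cP$.
\end{proposition}

\begin{proof}
We use a theorem of McCord \cite[Theorems 2 and 6]{McC66}: if $\pi$ is a map from a space $X$ to a poset $P$ such that $\pi^{-1}(P_{\ge x})$ is open and contractible for every $x \in P$, then $X$ is weakly equivalent to the order complex of $P$. By Lemma \ref{lemma:contractible}, this applies to the map $\Om \to \cP$ given by $T \mapsto A(T)$. Since $\T_\kappa \simeq \Om$ is a manifold, the weak equivalence yields a homotopy equivalence.
\end{proof}

\section{Complexes of tethers}\label{section:tethers}

The results of this section do not involve winding numbers. Versions in which the tethers start on the boundary are in \cite{HW10, HV17}, and contractibility for a disk is due to Damiolini \cite{Dam13}. We need tethers that start at an interior point, so we give the proofs. As usual, $(-1)$-connected means nonempty, and $d$-connected is no condition for $d \le -2$.

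\begin{definition}[Tether complexes]
Let $\Sigma$ be either a sphere with one \emph{base point}, or a closed disk with a finite nonempty set of base points on its boundary. Mark finitely many other points in the interior of $\Sigma$, each designated as a \emph{target} or an \emph{obstacle}. A \emph{tether} is an arc from a base point to a target. Let $\cC^+(\Sigma)$ be the simplicial complex whose simplices are the nonempty systems of tethers. Let $\cC(\Sigma) \subset \cC^+(\Sigma)$ consist of the systems whose tethers end at distinct targets.
\end{definition}

\begin{lemma}\label{lemma:surgery}
If there is at least one target, then $\cC^+(\Sigma)$ is contractible.
\end{lemma}

\begin{proof}
Fix a tether $\beta$. It suffices to homotope any simplicial map $K \to \cC^+(\Sigma)$, with $K$ finite, into the star of $\beta$. Choose a representative $\alpha_v$ for the image of each vertex $v$, so that adjacent vertices have representatives with disjoint interiors, and so that all crossings with $\beta$ are transverse and occur at distinct points.

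If there are any crossings, let $x$ be the first one along $\beta$ from its base point, and say $x \in \alpha_v$. Form a tether $\alpha_v'$ that runs beside $\beta$ from the base point until just before $x$, and then beside $\alpha_v$ to its target. By the choice of $x$, it is disjoint from $\alpha_v$, and from $\alpha_u$ for every neighbor $u$ of $v$. Replacing $\alpha_v$ by $\alpha_v'$ therefore gives a homotopic simplicial map, and it reduces the number of crossings. When no crossings remain, the image lies in the star of $\beta$.
\end{proof}

\begin{lemma}\label{lemma:tethers}
Suppose that $\Sigma$ has $q$ targets.
\begin{enumerate}
\item $\cC(\Sigma)$ is $(q-2)$-connected.
\item Suppose that $q \ge 1$, and that $\Sigma$ is either a sphere with exactly one obstacle, or a disk with one base point and no obstacles. Then $\cC(\Sigma)$ is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
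We induct on $q$, the case $q = 0$ being vacuous. Call a simplex $\tau$ of $\cC^+(\Sigma)$ \emph{bad} if every target that it reaches is reached by at least two of its tethers. Let $L_\tau$ be the subcomplex of $\cC(\Sigma)$ spanned by the tethers that are disjoint from $\tau$ and end at targets not reached by $\tau$. Every simplex outside $\cC(\Sigma)$ has a unique maximal bad face. It follows that $\cC^+(\Sigma)$ is built from $\cC(\Sigma)$ by attaching the contractible complexes $\tau * L_\tau$ along $\partial \tau * L_\tau$, for $\tau$ bad, in order of increasing dimension.

Suppose that $\tau$ has $t$ tethers and reaches $t'$ targets, so that $t > t' \ge 1$. Cutting along $\tau$ divides $\Sigma$ into disks $\Sigma_i$. Each has at least one boundary point lying over a base point of $\Sigma$, and we take all such points as its base points. Then $L_\tau$ is the join of the complexes $\cC(\Sigma_i)$. The disks contain $q - t'$ targets in all, so by induction $L_\tau$ is $(q-t'-2)$-connected. As $\partial \tau \cong S^{t-2}$, the join $\partial\tau * L_\tau$ is $(q + t - t' - 3)$-connected, and hence $(q-2)$-connected. The pair $(\cC^+(\Sigma), \cC(\Sigma))$ is therefore $(q-1)$-connected, and (1) follows from Lemma \ref{lemma:surgery}.

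In the situation of (2), any two tethers of $\tau$ with the same target bound a bigon without obstacles. Choose an innermost such bigon $D$. No tether of $\tau$ enters $D$: it would end either at the corner of $D$, or at an interior target together with a second tether of $\tau$, and in both cases we would find a smaller bigon. So $D$ is one of the disks $\Sigma_i$, and it has one base point and no obstacles. It contains a target, because its sides are not isotopic. By induction $\cC(D)$ is contractible, and hence so is $\partial\tau * L_\tau$. Thus $\cC(\Sigma) \to \cC^+(\Sigma)$ is a homotopy equivalence.
\end{proof}

\section{Connectivity}\label{section:connectivity}

We now prove that $\cP$ is $(p-2)$-connected. The induction changes the sphere, so in this section $S$ is an arbitrary weighted sphere and $\psi$ is an arbitrary winding number function on it. We also need a relative version of $\cP$.

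\begin{definition}[Relative spanning systems]
Let $M$ be an admissible system, possibly empty, with at most one arc at each root. A root is \emph{free} if no arc of $M$ starts there. Let $\cP(S,M)$ be the poset of admissible systems disjoint from $M$ that contain an arc at every free root, and no arc at any other root.
\end{definition}

Thus $\cP(S, \emptyset) = \cP$. If there are no free roots, then $\cP(S,M)$ is a point, namely the empty system.

\begin{theorem}\label{theorem:connectivity}
If $S$ has $p$ critical points, then $\cP(S,M)$ is $(p-2)$-connected.
\end{theorem}

The proof is given in Section \ref{subsection:induction}, after three lemmas. We use two facts about posets \cite[1.3 and Proposition 1.6]{Qui78}. Poset maps $\phi, \phi'$ with $\phi \le \phi'$ are homotopic. A poset map $\pi: P \to Q$ is a homotopy equivalence if $\pi^{-1}(Q_{\ge x})$ is contractible for every $x \in Q$.

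\subsection{Forgetting a root}

Fix a free root $z$. Let $\cQ$ be the poset of admissible systems disjoint from $M$ that contain an arc at every free root except $z$, and no other arcs. For $A \in \cQ$, the system $M \cup A$ has an arc at every root except $z$. Let $\Pi_A$ be its polygon containing $z$. If $\Pi_A$ has $2m$ sides, then by Lemma \ref{lemma:polygon} its critical points have total weight $m$. In particular, $\Pi_A$ contains a critical point. Let $\widehat \Pi_A$ be the sphere obtained by collapsing $\partial \Pi_A$ to a marked point $*$.

\begin{lemma}\label{lemma:forget}
The map $\pi: \cP(S,M) \to \cQ$ that deletes the arcs at $z$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $A \in \cQ$. The poset $\pi^{-1}(\cQ_{\ge A})$ deformation retracts to $\pi^{-1}(A)$, by deleting the arcs that neither lie in $A$ nor start at $z$. In turn, $\pi^{-1}(A)$ is the face poset of the complex $\mathcal A$ of nonempty admissible systems of arcs at $z$ in $\Pi_A$. Regard $*$ as the base point of $\widehat\Pi_A$, with $z$ as the only target and the critical points as obstacles. We claim that the natural map $\mathcal A \to \cC^+(\widehat\Pi_A)$ is an isomorphism. Given this, $\mathcal A$ is contractible by Lemma \ref{lemma:surgery}, and we are done.

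The root arcs lying over a given tether are obtained from one another by sliding the endpoint around $\partial \Pi_A$. By Lemma \ref{lemma:polygon}(2), sliding counterclockwise from one $\infty$-corner to the next lowers $\psi$ by $1$. So exactly one of these arcs is admissible, and the map is bijective on vertices. Now take a simplex of $\cC^+(\widehat\Pi_A)$. Its arcs cut $\widehat\Pi_A$ into bigons, of weights $K_1, \dots, K_s \ge 0$ in counterclockwise order about $z$, and $\sum K_i = m$. Realize the arcs disjointly in $\Pi_A$, and slide their endpoints to $\infty$-corners, preserving the cyclic order, so that the first arc is admissible and the $i$th sector contains exactly $K_i$ root corners. By Lemma \ref{lemma:polygon}(2), all the arcs are then admissible. So the map is bijective on simplices.
\end{proof}

\subsection{Moving a cancelling pair}

For a system $\tau$ of arcs starting at $z$, let $\cQ_\tau \subset \cQ$ consist of the systems disjoint from $\tau$. This subposet is closed downward, so it spans a subcomplex of the order complex. The next lemma exploits the fact that a root and a simple critical point have total weight zero.

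\begin{lemma}\label{lemma:push}
Let $\delta$ be an arc from $z$ to a simple critical point $w$. Let $\epsilon$ be an arc from $z$ to either $\infty$ or a critical point other than $w$. Suppose that $\delta$, $\epsilon$ and $M$ are disjoint from one another. Then every map from a sphere to $\cQ_\delta$ is homotopic in $\cQ_\delta$ to a map into $\cQ_{\{\delta, \epsilon\}}$.
\end{lemma}

\begin{proof}
It suffices to deform the inclusion of a finite subposet $K \subset \cQ_\delta$. Let $I$ be the finite set of arcs occurring in elements of $K$. Consider families $(\alpha_v)_{v \in I}$ of embedded paths with the following properties:
\begin{itemize}
\item $\alpha_v$ is an admissible root arc at the same root as $v$, and is disjoint from $M$ and $\delta$;
\item $\alpha_u$ and $\alpha_v$ have disjoint interiors whenever $u \ne v$ lie in a common element of $K$;
\item the crossings with $\epsilon$ are transverse, finite in number, and occur at distinct points.
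\end{itemize}
Such a family defines a poset map $\phi: K \to \cQ_\delta$, sending $A$ to the set of isotopy classes of the $\alpha_v$ with $v \in A$. The inclusion arises in this way.

If there are any crossings, let $x$ be the first one along $\epsilon$ from $z$, and say $x \in \alpha_v$. The path from $x$ to $z$ along $\epsilon$, continued along $\delta$ to $w$, meets the family only at $x$. Take a parallel copy of $\alpha_v$ on the side facing this path, and push a finger of it around the path. Call the result $\alpha_v'$. The bigon between $\alpha_v$ and $\alpha_v'$ contains only the marked points $z$ and $w$, so $\alpha_v'$ is admissible by \eqref{equation:bigon}. Moreover, $\alpha_v'$ is disjoint from $\alpha_v$, from $M$ and $\delta$, and from every $\alpha_u$ that is disjoint from $\alpha_v$.

Replacing $\alpha_v$ by $\alpha_v'$ thus gives another such family, with one fewer crossing. Its map $\phi'$ is homotopic to $\phi$, since both are bounded above by the poset map $A \mapsto \phi(A) \cup \phi'(A)$. When no crossings remain, the image lies in $\cQ_{\{\delta,\epsilon\}}$.
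\end{proof}

\subsection{A nerve lemma}

In the usual nerve theorem, the pieces indexed by vertices must be $d$-connected. We need to weaken this slightly.

\begin{lemma}\label{lemma:nerve}
Let $d \ge 0$, let $X$ be a CW complex, and let $C$ be a simplicial complex. For each nonempty simplex $\sigma$ of $C$, let $X_\sigma \subset X$ be a subcomplex, with $X_\sigma \subset X_\tau$ whenever $\tau \subset \sigma$. Assume:
\begin{enumerate}
\item for each cell $e$ of $X$, the subcomplex $C_e = \{\sigma \mid e \subset X_\sigma\}$ of $C$ is contractible;
\item $C$ is $d$-connected;
\item $X_\sigma$ is $(d - \dim\sigma)$-connected whenever $\dim \sigma \ge 1$;
\item for each vertex $v$, $X_v$ is $(d-1)$-connected, and every map $S^d \to X_v$ is null-homotopic in $X$.
\end{enumerate}
Then $X$ is $d$-connected.
\end{lemma}

\begin{proof}
Let $E = \bigcup_\sigma X_\sigma \times \sigma \subset X \times C$. The part of $E$ over an open cell $e$ of $X$ is $e \times C_e$. By (1) and induction over the skeleta of $X$, the projection $E \to X$ is a homotopy equivalence.

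For each vertex $v$, attach $(d+1)$-cells to $X_v$ to obtain a $d$-connected complex $X_v'$. Put $X_\sigma' = X_\sigma$ for $\dim \sigma \ge 1$, and let $E' = \bigcup_\sigma X_\sigma' \times \sigma$. By (4), the projection $E \to X$ extends over $E'$. So $X$ is a retract of $E'$ up to homotopy, and it suffices to show that $E'$ is $d$-connected.

Let $E'' = \bigcup_\sigma \Cone(X_\sigma') \times \sigma$, where the cone on the empty set is a point. Sliding to the cone points deformation retracts $E''$ to $C$, so $E''$ is $d$-connected. We can build $E''$ from $E'$ by attaching the pairs
\[
(\Cone(X_\sigma'), X_\sigma') \times (\sigma, \partial\sigma)
\]
in order of increasing dimension of $\sigma$. The first factor is $(d - \dim\sigma + 1)$-connected, so the product is $(d+1)$-connected. Hence $(E'', E')$ is $(d+1)$-connected, and $E'$ is $d$-connected.
\end{proof}

\subsection{The induction}\label{subsection:induction}

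\begin{proof}[Proof of Theorem \ref{theorem:connectivity}]
We induct on the number of free roots, over all triples $(S, \psi, M)$ at once. If there are no free roots, then $\cP(S,M)$ is a point. Otherwise fix a free root $z$. By Lemma \ref{lemma:forget}, it suffices to show that $\cQ$ is $(p-2)$-connected.

Let $\cC$ be the complex of systems of arcs that join $z$ to distinct critical points and are disjoint from $M$. After collapsing the tree $M \cup \{\infty\}$ to an obstacle, and regarding the other free roots as obstacles too, this is the tether complex of a sphere with base point $z$ and $p$ targets. By Lemma \ref{lemma:tethers}, $\cC$ is $(p-2)$-connected. Call a vertex of $\cC$ \emph{cancelling} if it ends at a simple critical point. The inductive hypothesis is used in two ways.

\para{Claim 1} \emph{Let $\sigma$ be a simplex of $\cC$ with $t$ tethers, other than a single cancelling vertex. Then $\cQ_\sigma$ is $(p-t-1)$-connected.}

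The union of the tethers is a tree containing $z$ and $t$ critical points, and our assumption says that its weight is positive. Collapse it to a critical point of that weight. The result $S/\sigma$ is a weighted sphere with $n-1$ roots and $p-t+1$ critical points. If $\alpha, \beta$ are root arcs at the same root that miss $\sigma$, then a chain bounded by $\alpha - \beta$ has constant multiplicity along $\sigma$. So $\lk(\alpha,\beta)$ is unchanged by the collapse, and $\psi$ descends to a winding number function on $S/\sigma$. With respect to this function,
\[
\cQ_\sigma \cong \cP(S/\sigma, M).
\]
There is one fewer free root, so the claim follows by induction.

\para{Claim 2} \emph{Let $\delta$ be a cancelling vertex. Then there is an admissible root arc $\alpha$ at $z$ disjoint from $\delta$ and $M$, and $\cQ_\alpha$ is $(p-2)$-connected.}

The complement of $\delta \cup M$ is connected, so there is some root arc at $z$ disjoint from both. Let $c$ be the boundary of a regular neighborhood of $\delta$. The twist $T_c$ fixes $\delta$ and $M$, and by \eqref{equation:twist} it changes the winding number of any root arc at $z$ by the same amount $\pm 1$. A suitable power of $T_c$ therefore carries our arc to an admissible arc $\alpha$. Now
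\[
\cQ_\alpha = \cP(S, M \cup \{\alpha\}).
\]
Here there is one fewer free root, while the number of critical points is still $p$. The claim follows by induction.

\para{Conclusion} Suppose first that $p = 1$, so that we must show that $\cQ$ is nonempty. Take any vertex of $\cC$. According to whether it is cancelling or not, Claim 2 or Claim 1 provides a nonempty subposet of $\cQ$.

Now let $p \ge 2$. We apply Lemma \ref{lemma:nerve} with $d = p-2$, $X = \cQ$, $C = \cC$ and $X_\sigma = \cQ_\sigma$. Condition (2) was checked above, and (3) is Claim 1.

For (1), a cell of $\cQ$ is a chain of systems, and it lies in $\cQ_\sigma$ exactly when its largest element $A$ is disjoint from $\sigma$. Such $\sigma$ form the tether complex of $\widehat\Pi_A$, where now $z$ is the base point, the critical points of $\Pi_A$ are the targets, and $*$ is the only obstacle. There is at least one target, so this complex is contractible by Lemma \ref{lemma:tethers}(2).

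It remains to check (4) for a vertex $\delta$. If $\delta$ is not cancelling, then $\cQ_\delta$ is $(p-2)$-connected by Claim 1. Suppose that $\delta$ is cancelling. Since $p \ge 2$, it lies in an edge $\{\delta, \epsilon\}$ of $\cC$, and $\cQ_{\{\delta,\epsilon\}}$ is $(p-3)$-connected by Claim 1. By Lemma \ref{lemma:push}, every sphere in $\cQ_\delta$ can be deformed into this subposet, so $\cQ_\delta$ is $(p-3)$-connected as well. Finally, take $\alpha$ as in Claim 2, and apply Lemma \ref{lemma:push} with $\alpha$ in place of $\epsilon$. It shows that every map $S^{p-2} \to \cQ_\delta$ can be deformed into $\cQ_{\{\delta,\alpha\}} \subset \cQ_\alpha$. As $\cQ_\alpha$ is $(p-2)$-connected, the map is null-homotopic in $\cQ$.

All four conditions hold, and so $\cQ$ is $(p-2)$-connected.
\end{proof}

\section{Proofs of the main results}\label{section:proofs}

We return to the sphere $S = S_{f_0}$ and the function $\psi = \psi_{f_0}$. To finish, we must show that spheres really do occur in $\T_\kappa$. The reason is that the framed braid group contains an abelian subgroup of larger rank than an aspherical stratum could support.

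\begin{lemma}\label{lemma:notcontractible}
If $p \ge 2$, then $\T_\kappa$ is not contractible.
\end{lemma}

\begin{proof}
Choose two roots $z_1, z_2$, and label the critical points $w_1, \dots, w_p$. Take disjoint nested curves $c_0, \dots, c_p$ in $\C$ such that $c_j$ encloses exactly $z_1, z_2, w_1, \dots, w_j$. Since $n \ge p+1 \ge 3$, none of them encloses all the marked points. So the twists $T_{c_j}$ and $\Delta^2$ generate a subgroup $\Z^{p+2} \le PB_{n+p}$. By \eqref{equation:twist}, the homomorphism $\chi$ of \eqref{equation:chi} kills $\Delta^2$, and sends each $T_{c_j}$ to a multiple of $e_{z_1} + e_{z_2}$. Therefore $B_\kappa[\psi]$ contains a copy of $\Z^{p+1}$.

If $\T_\kappa$ were contractible, the variety $Y_\kappa$ of Section \ref{subsection:cover} would be a classifying space for a finite-index subgroup of $B_\kappa[\psi]$. But $Y_\kappa$ is smooth and affine of dimension $p$, so it has the homotopy type of a CW complex of dimension at most $p$ \cite{AF59}. Such a complex cannot be a classifying space for a group containing $\Z^{p+1}$.
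\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:wedge}]
By Proposition \ref{proposition:model}, $\T_\kappa \simeq \cP$. This complex is countable, has dimension at most $p-1$ by \eqref{equation:dim}, and is $(p-2)$-connected by Theorem \ref{theorem:connectivity}. It is therefore homotopy equivalent to a wedge of at most countably many $(p-1)$-spheres. We must show that there are infinitely many.

The group $G = B_\kappa[\psi]/\langle\Delta^2\rangle$ acts on $\cP$. It is infinite, since by \eqref{equation:chi} it contains the commutator subgroup of $PB_{n+p}/\langle\Delta^2\rangle$, and $n+p \ge 3$. Call $A \in \cP$ \emph{full} if $|A| = n+p-1$, so that each of its polygons contains exactly one critical point. A mapping class that fixes every arc of a full system is trivial, by the Alexander method \cite[Section 2.3]{FM12}. So full systems have finite stabilizers in $G$. Each $(p-1)$-simplex of $\cP$ has exactly one full vertex.

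If $p = 1$, it follows that $\cP$ is an infinite discrete set. If $p \ge 2$, then by Lemma \ref{lemma:notcontractible} there is a nonzero simplicial $(p-1)$-cycle $\xi$. Let $F$ be the finite set of full vertices in its support. Only finitely many $b \in G$ satisfy $bF \cap F \ne \emptyset$, so $F$ has infinitely many pairwise disjoint translates. The corresponding translates of $\xi$ have no simplices in common. As they are cycles of top dimension, they are linearly independent in $H_{p-1}(\cP)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:pi1}]
For $p \ge 3$, Theorem \ref{mainthm:wedge} shows that $\T_\kappa$ is connected and simply connected. It is thus the universal cover of the stratum, and $\rho$ is an isomorphism onto $B_\kappa[\psi]$ by \eqref{equation:exact}. In particular, $\pi_{p-1}$ of the stratum is nonzero. For $p \le 2$, each component of $\T_\kappa$ has the homotopy type of a point or a graph, so the stratum is aspherical.
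\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:roots}]
The image of $\bar\rho$ is $\ker(\phi_\kappa)$ by \cite[Corollary B]{Sal24}. The kernel of the forgetful map $B_\kappa \to B_n$ is $B_\kappa(\C \setminus Z)$, so Theorem \ref{mainthm:pi1} identifies $\ker(\bar\rho)$ with the stabilizer of $\psi$ in $B_\kappa(\C \setminus Z)$. Let $b \in B_\kappa(\C \setminus Z)$, and let $\alpha$ be a root arc. If we ignore the critical points, then $\alpha$ is isotopic to $b\alpha$, and $\psi$ changes by $\pm k_j$ each time this isotopy crosses the $j$th critical point. Adding up these changes gives
\[
\psi(b\alpha) - \psi(\alpha) = \pm \langle \AJ_\kappa(b), \alpha\rangle,
\]
where the brackets denote algebraic intersection. A class in $H_1(\C \setminus Z;\Z)$ vanishes exactly when it pairs trivially with every root arc. So $b$ fixes $\psi$ if and only if $\AJ_\kappa(b) = 0$.
\end{proof}

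\begin{proof}[Proof of Corollary \ref{corollary:isores}]
By \cite[Theorem 1.3]{CMST26}, the residue map on $\cH$ is a locally trivial fibration over the set of nonresonant vectors. This set is connected and contains $\lambda_0 = (1, \dots, 1, -n)$. Transport along a path in it gives a homeomorphism between any two fibers that commutes, up to homotopy, with their inclusions into $\cH$. So we may assume that $\lambda = \lambda_0$.

Recording the residue at the last pole identifies $\cH$ with $\mathcal M_{0,n+p+1} \times \C^*$, and the second coordinate is constant on the fiber. The preimage of the fiber in $\Teich(S)$ is the disjoint union of the translates of $\Om$ under $B_\kappa$, because the stratum $\Conf_n(\C)[\kappa]$ is connected. As $p \ge 2$, each translate is connected. So the cover of $\cF$ corresponding to the kernel of $\pi_1(\cF) \to \pi_1(\cH)$ is homeomorphic to $\Om \simeq \T_\kappa$, and Theorem \ref{mainthm:wedge} applies.
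\end{proof}

\end{document}
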